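\documentclass{amsproc}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemm}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\K}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\g}{\mathfrak g}
\newcommand{\bg}{\bar{\mathfrak g}}
\newcommand{\h}{\mathfrak h}
\newcommand{\kk}{\mathfrak k}
\newcommand{\z}{\mathfrak z}
\newcommand{\LL}{\mathfrak L}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The first Kac--Weisfeiler conjecture]
{The first Kac--Weisfeiler conjecture\\ and Drinfel'd twists in the modular case}
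\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the first Kac--Weisfeiler conjecture in every characteristic $p>0$: the largest dimension of a simple module over a finite-dimensional restricted Lie algebra $\g$ is $p^{(\dim\g-\ind\g)/2}$. For $p>3$ we pass to a smaller Lie algebra by a Hamiltonian reduction whose quantum corrections vanish for reasons of weight, and we use the classification of simple Lie algebras. For $p=2,3$ we use a semisimplification functor instead. It follows that every Drinfel'd twist of a restricted enveloping algebra is, up to gauge, supported on a quasi-Frobenius subalgebra.
\end{abstract}

\maketitle

\section{Introduction and Definitions}

Hu and Wang \cite{HW} deformed the restricted enveloping algebra of the Jacobson--Witt algebra by explicit Drinfel'd twists. Each of their twists lives on a Frobenius subalgebra, a sum of two-dimensional nonabelian Lie algebras. Gelaki \cite{Ge} later showed that any twist of $\mathbf u(\g)$ comes from a restricted subalgebra $\h$ having an irreducible projective representation of dimension $p^{\dim\h/2}$. Must $\h$ be quasi-Frobenius, as Drinfel'd's theory in characteristic $0$ suggests? This is the extreme case of an older question: how large can a simple module be?

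Let $M(\g)$ be the largest dimension of a simple $\g$-module, and $\ind\g$ the least dimension of a coadjoint stabilizer. In 1971 Weisfeiler and Kac \cite{KW} conjectured a formula for $M(\g)$ and proved it for completely solvable algebras. Premet and Skryabin \cite{PSk} established the lower bound in general, and the formula itself when some stabilizer is a torus. Particular algebras of Cartan or Melikyan type are studied in \cite{SkP,MP,Ma}. Martin, Stewart and Topley \cite{MST} proved the formula for restricted subalgebras of $\mathfrak{gl}_d$ when $p\gg d$, and Shi \cite{Shi} recently proved it for $p>\dim\g$. It fails for some non-restricted algebras \cite{To}. We prove it in full.

\begin{theorem}\label{main}
If $\g$ is a finite-dimensional restricted Lie algebra over an algebraically closed field $\K$ of characteristic $p>0$, then
$$M(\g)=p^{(\dim\g-\ind\g)/2}.$$
\end{theorem}

For $p>3$ we consider a minimal counterexample. Its radical is removed by the known abelian and Heisenberg steps (see \cite{KW,Shi}). The main step, in Section 2, eliminates canonical pairs inside a filtered ideal. It is modelled on Weinstein's splitting theorem and on Premet's construction of finite $W$-algebras \cite{Pr}. The new point is a choice of weights for which what remains is again a Lie algebra, with exactly the classical relations. In Section 3 we show that every nonclassical minimal ideal has such a filtration. Section 4 treats $p=2,3$ without any classification and gives the consequences.

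\subsection{Index and simple modules}
A Lie algebra is \emph{restrictable} if it admits a $p$-map, that is, if every $(\ad a)^p$ is inner. Quotients of restrictable algebras are restrictable. For $\xi\in\g^*$ put $\om_\xi(a,b)=\xi([a,b])$. Let $2d(\xi)$ be the rank of $\om_\xi$, and put $r(\g)=\max d(\xi)=(\dim\g-\ind\g)/2$. We use two facts about a restricted $\g$ with centre $\z$.

\smallskip
(F1) $M(\g)\ge p^{r(\g)}$, with equality if the radical of some $\om_\xi$ is a torus \cite{PSk}.

(F2) $M(\g)$ is the PI degree of $U(\g)$. Let $Z_0\subset U(\g)$ be generated by $\z$ and the $p$-centre. Over a dense open subset of $\Spec Z_0$, all simple modules have dimension $M(\g)$ \cite{Za,PSk}.

\smallskip
So it remains to prove $M(\g)\le p^{r(\g)}$.

\subsection{The homogenized enveloping algebra}
Let $U_t(\g)$ be generated over $\K[t]$ by $\g$, with relations $ab-ba=t[a,b]$. The elements $\zeta(a)=a^p-t^{p-1}a^{[p]}$ are central, and $U_t(\g)/(t)$ is the Poisson algebra $S(\g)$. Write $X_f=\{f,\cdot\}$. The next lemma is known (cf. \cite{BK}).

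\begin{lemm}\label{ham}
Let $p>2$. For every $f\in S(\g)$ there is $F\in S(\g)$ with $X_f^p=X_F$.
\end{lemm}
\begin{proof}
The set of such $f$ contains $\g$, and it is a subspace by Jacobson's formula. It is closed under squaring, since $X_f(f)=0$ gives $(fX_f)^p=f^pX_f^p=X_{f^pF}$. So it is a subalgebra.
\end{proof}

\subsection{Simple Lie algebras}\label{simple}
Let $p>3$. Let $\OO=\OO(m;\underline n)$ be the divided power algebra, $W=W(m;\underline n)$ its algebra of special derivations, and $\Om$ its de Rham complex. Let $\int$ denote the top coefficient of a function or of an $m$-form. In the completed divided power algebra $\widehat\OO$ put
$$\varepsilon=\exp\Bigl(\sum c_ix_i^{(p^{n_i})}\Bigr),\qquad \Om_s=\varepsilon^s\Om\quad(s\in\mathbb F_p).$$
Then $\Om^i_s$ and $\Om^{m-i}_{-s}$ are dual under $\int$. If $\varepsilon\ne1$, which we call the \emph{twisted} case, the complexes $\Om_s$ with $s\ne0$ are acyclic \cite{SkN}. We write $\sigma^{(r)}$ for the divided power of a $2$-form.

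By the classification theorem \cite{PSt,St}, a nonclassical simple Lie algebra $N$ is one of the following.

\smallskip
(W) $N=W$.

(S) $N=\{a\in W\mid i_av\in d\Om^{m-2}_1\}$, where $m\ge3$ and $v\in\Om^m_1$ is a volume form.

(H) $m=2r$ and $\sigma_0\in\Om_1^2$ is symplectic. Let $\Gamma=\Om^0_1$ be the Lie algebra of Hamiltonians and $\Gamma_0=\{f\in\Gamma\mid f\sigma_0^{(r)}\text{ is exact}\}$. Then $N$ consists of the Hamiltonian fields $a_f$ with $f\in\Gamma_0$.

(K) $m=2r+1$, and $\Gamma=\OO$ is the algebra of contact Hamiltonians, with fields $a_f$. Then $N=\Gamma_0$, which is $\Gamma$ if $p\nmid r+2$ and $\ker\int$ otherwise.

(M) $p=5$, $m=2$, and $N=W\oplus\OO\oplus\widetilde W$ is a Melikyan algebra.

\smallskip
In the first four cases each derivation of $N$ is induced by an element of $W+\sum_{j\ge1}\K\pa_i^{p^j}$ which preserves the defining form up to a factor, a scalar one in (S) and (H). In case (M), $\Der N=N+\sum_{j\geq1}\K\pa_i^{p^j}$. See \cite{SkD} and \cite[\S7.1]{St}.

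We need the following description of $2$-cocycles with values in $\K$. Statements (C1)--(C3) are from \cite{Dz,Fa1,Fa2}, and (C4) is elementary.

\smallskip
(C1) $H^2(W)=0$ for $m\ge2$. For $m=1$ it is spanned by $\int f'''g$.

(C2) For the graded algebra of type (S) with $m\ge4$, $\dim H^2=\binom m2$. Thus the cocycles are the forms $\om_\sigma(a,b)=\int\sigma(a,b)v$, with $\sigma$ a closed $2$-form.

(C3) In type (K), $H^2=0$ unless $p\mid r+2$ or $p\mid r+3$. If $p\mid r+2$, then $\dim H^2=m+1$. It is spanned by $\int(\pa_mf)g$ and by the forms $\int\beta(a_f)g$ with $\beta$ a closed $1$-form.

(C4) If $N$ has a nondegenerate invariant symmetric form $B$, every cocycle is $B(\delta\,\cdot,\cdot)$ with $\delta\in\Der N$. We use this in the following cases:
\begin{itemize}
\item untwisted (S) with $m=3$, where $B(d\gamma,d\gamma')=\int\gamma\wedge d\gamma'$;
\item (H), untwisted or with $p\mid r+2$, where $B(f,g)=\int fg\sigma_0^{(r)}$;
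\item (K) with $p\mid r+3$, where $B(f,g)=\int fg$;
\item (M), where $B(f,g)=\int fg$ and $B(a,\tilde b)=\int\det(a,b)$.
\end{itemize}

\subsection{An induction lemma}

\begin{lemm}\label{mackey}
Let $\kk$ be restrictable, $\mathfrak a$ an abelian ideal, $V$ a simple $\kk$-module and $\lambda\in\mathfrak a^*$ an eigenvalue of $\mathfrak a$ on $V$. Put $\kk_\lambda=\{x\mid\lambda([x,\mathfrak a])=0\}$ and $\h=\kk_\lambda/\ker\lambda$. Then $\h$ is restrictable. If $M(\h)\le p^{r(\h)}$, then $\dim V\le p^{d(\eta)}$ for some $\eta\in\kk^*$ extending $\lambda$.
\end{lemm}
\begin{proof}
The subalgebra $\kk_\lambda$ is closed under the $p$-map. Let $\ell$ be its codimension. The $\lambda$-eigenspace of $V$ contains a simple $\h$-module $V'$. Since $x^p-x^{[p]}$ acts on $V$ by a scalar, $\dim V\le p^\ell\dim V'$. As $d$ is invariant under scaling, $r(\h)$ is attained at a linear form inducing $\lambda$ on $\mathfrak a$. Extend this form to $\eta\in\kk^*$. Then $\mathfrak a$ is isotropic for $\om_\eta$, with orthogonal space $\kk_\lambda$. Hence $d(\eta)=\ell+r(\h)$.
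\end{proof}

\section{Reduction along a filtered ideal}

In Sections 2 and 3 we assume $p>3$. We suppose that $\g$ is restrictable with $M(\g)>p^{r(\g)}$, and that the pair $(\dim[\g,\g],\dim\g)$ is lexicographically minimal among such algebras. Put $\bg=\g/\z$. The forms $\om_\xi$ descend to $\bg$.

\subsection{Removing the radical}

\begin{lemm}\label{rad}
$\dim\z\le1$, and $\bg$ is semisimple.
\end{lemm}
\begin{proof}
Let $V$ be simple of dimension $M(\g)$, and apply Lemma \ref{mackey} to an abelian ideal. Minimality forces $\h=\g$. So the ideal is central, has dimension at most $1$, and acts faithfully on $V$.

Suppose that $\mathfrak n/\z$ is a nonzero abelian ideal of $\bg$. The centre of $\mathfrak n$ is an abelian ideal of $\g$, so $\mathfrak n=E\oplus\z$ is a Heisenberg algebra. Let $\dim E=2\ell$. Then $\g=\g_1\oplus E$, where $\g_1=\{x\mid[x,E]\subset E\}$ is restrictable.

For $a\in E$ the element $a^p$ is central in $U(\g)$. So $\mathfrak n$ generates a matrix algebra of size $p^\ell$ in $\End V$. For $x\in\g_1$ let $\rho(x)$ be the symmetrized quadratic expression in $E$ which induces $\ad x$ on $E$. Then $x\mapsto x-\rho(x)$ is a representation of $\g_1$ commuting with this matrix algebra. Hence $\dim V\le p^\ell M(\g_1)\le p^{\ell+r(\g_1)}$. Linear forms vanishing on $E$ show that $r(\g)\ge\ell+r(\g_1)$, a contradiction.
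\end{proof}

\subsection{Reducing filtrations}

\begin{defi}\label{red}
Let $N$ be a perfect ideal of $\bg$. Consider a decreasing filtration $N_j$, $j\in\frac13\mathbb Z$, with
$$N=N_{-1},\qquad [N_i,N_j]\subset N_{i+j},\qquad[\bg,N_j]\subset N_{j-1}.$$
Let $e\ge0$, $h>2e+2$ and $h'\in\{h,h+1\}$ be such that $N_{>e}\ne0$ and $N_{>h'}=0$. If $h'=h+1$, we require $h$ and all degrees to be integers. The filtration is \emph{reducing} if, for generic $\xi\in\g^*$, we have $\om_\xi(N_i,N_j)=0$ for $i+j>h'$, and one of the following holds.

(a) If $j>e$, $a\in N_j$ and $\om_\xi(a,N_{h-j})=0$, then $a\in N_{>j}$.

(b) $h'=h$, $e=0$, $N=N_0$, and the form of degree $h$ induced by $\om_\xi$ on $\gr N$ has rank $\max_\eta\operatorname{rank}(\om_\eta|_N)$.
\end{defi}

Fix such an ideal for the rest of this section. The preimage $\widetilde N_h$ of $N_h$ in $\g$ is abelian, since $2h>h'$. Its elements satisfy $(\ad a)^3=0$, since $2h-1>h'$, and so $a^p\in Z_0$. We may therefore fix $\xi$ as in Definition \ref{red} with the following further property.

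\smallskip
(G) Some point of the open set in (F2) takes the value $\xi(c)$ on $c\in\z$ and the value $\xi(a)^p$ on $a^p$, for all $a\in\widetilde N_h$.

\smallskip
Write $\om=\om_\xi$. Extend the filtration to $\bg$ by $\bg_{-1}=\bg$ and $\bg_j=N_j$ for $j>-1$.

\begin{lemm}\label{refilter}
After lowering some degrees by $\frac12$, we still have a Lie filtration with $\bg=\bg_{-1}$, and $\om(\bg_i,\bg_j)=0$ for $i+j>h$. The form $\bar\om$ of degree $h$ induced on $\gr N$ is nonzero. In case \textup{(a)} its radical lies in degrees $\le e$.
\end{lemm}
\begin{proof}
If $h'=h$, no change is needed. Let $h'=h+1$. Choose a graded complement to the radical of the form of degree $h'$ on $\gr N$, and lift it to $E\subset N$. Put $F=E^\perp\subset\bg$. Then $\bg=E\oplus F$ as a filtered space, $E\subset N_0$, and $\om(F_i,\bg_j)=0$ for $i+j>h$. Lower all degrees in $E$ by $\frac12$.

The filtration property could fail only for the $E$-component of $[a,b]$ with $a,b\in F$. Let $c$ run over an adapted basis of $E$, and let $c^*\in E$ be the dual basis, so that $c^*$ has old degree at least $h'-\deg c$. Up to sign, the coefficient of $c$ in $[a,b]$ is
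$$\om([a,b],c^*)=\om(a,[b,c^*])-\om(b,[a,c^*]).$$
This vanishes unless $\deg c\ge\deg a+\deg b+1$ in the old degrees. So the new filtration is a Lie filtration. Now $\bar\om$ is nondegenerate on $\gr E$, and (a) applies to $F\cap N$.
\end{proof}

Choose a basis of $\bg$ adapted to the filtration and to $N$, as follows. The elements $q_1,\dots,q_n,s_1,\dots,s_n\in N$, where $n\ge1$, give a symplectic basis of a complement to the radical of $\bar\om$, with
$$\deg q_i+\deg s_i=h,\qquad\deg q_i\ge h/2.$$
The other basis elements in $N$ give a basis of that radical. In case (b) we call them $y_j$, and in case (a) there are no $y_j$. All remaining basis elements of $\bg$ are called $x_k$. Define the \emph{weight} of a basis element by $w(a)=h-\deg a$. Then $-1\le w(a)\le h+1$ and $w(x_k)\ge h-e$.

\subsection{Elimination of canonical pairs}
Give $u$ weight $1$ and $t$ weight $h$, and write $\K[u]$ for the polynomial ring in $u^{1/6}$. Let $[a,b]=\sum\gamma_{ab}^cc$ in our basis. Let $A$ be the graded $\K[u,t]$-algebra generated by this basis, with the relations
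$$ab-ba=t\Bigl(\sum_c\gamma^c_{ab}u^{\deg c-\deg a-\deg b}c+\om(a,b)u^{h-\deg a-\deg b}\Bigr)$$
and $a^p=0$ for $w(a)\le0$. The last relations factor out central elements. So $A$ has a PBW basis over $\K[u,t]$, in which generators of weight $\le0$ have exponents $<p$. The algebra $A/(u^{1/6}-1)$ is a quotient of $U_t(\g)$, in which a generator $a$ is the image of $\tilde a-\xi(\tilde a)$ for any lift $\tilde a\in\g$.

The weights of $A$ are bounded below, and its component of weight $0$ is a local algebra. Let $P$ be the Poisson algebra $A/tA$, and let $\mathfrak m$ be its ideal generated by $u^{1/6}$ and the generators. We may replace the generators by any homogeneous elements whose classes form a basis of $\mathfrak m/(\mathfrak m^2+u^{1/6}P)$. By the graded Nakayama lemma they again give a PBW basis.

There is an anti-automorphism $f\mapsto f^\top$ of $A$ which fixes $u^{1/6}$ and the generators and sends $t$ to $-t$. It induces the identity on $P$. Call $f$ \emph{symmetric} if $f^\top=f$. Let $A_N$ be the subalgebra generated by $N$, $u^{1/6}$ and $t$. Let $J$ be the set of those $q_i$ with $w(q_i)<0$. It contains all generators of negative weight. Its elements commute. Let $C$ be the centralizer of $J$ in $A$, and put $\bar A=C/JC$.

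\begin{lemm}\label{darboux}
The generators can be changed by elements of $A_N$, keeping them symmetric and homogeneous and keeping $J$, so that the following holds.

\textup{(i)} For $q_i\in J$, the derivation $t^{-1}\ad q_i$ of $A$ sends $s_i$ to $1$ and kills the other generators.

\textup{(ii)} The algebra $\bar A$ has no negative weights. For $q_i\notin J$, the derivation $t^{-1}\ad q_i$ of $\bar A$ sends $s_i$ to $1$ and kills the other generators lying in $C$.

\textup{(iii)} An element of $\bar A$ of weight $\le h+2$ which commutes with all $q_i$ is a $\K[u,t]$-combination of ordered monomials in the $q_i,y_j,x_k$.
\end{lemm}
\begin{proof}
We treat the $q_i$ one at a time. Put $D=t^{-1}\ad q_i$, and suppose that the derivation $D^p$ kills the generators. The element $\kappa=D^{p-1}(s_i^{p-1})$ has weight $0$, has constant term $-1$, and is killed by $D$. So it is invertible. Replace $s_i$ by $\kappa^{-1}D^{p-2}(s_i^{p-1})$, so that $Ds_i=1$. Then replace every other generator $f$ by
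$$\sum_{j=0}^{p-1}\frac{(-s_i)^jD^jf}{j!},$$
which is killed by $D$. Since $D$ commutes with $\top$, we may symmetrize all the new generators. Their linear terms are unchanged, except that an $x_k\notin N$ may change by a multiple of $s_i$. The commutation relations with the $q_j$ already treated are preserved.

For $q_i\in J$ we have $D^p=0$ on $A$, and the procedure does not change $J$. This gives (i). By (i), $C$ is spanned by the PBW monomials in which the partners $s_i$ of $J$ have exponents divisible by $p$. Those monomials which do not involve $J$ form a basis of $\bar A$, so $\bar A$ has no negative weights.

Now run the procedure in $\bar A$ for the remaining $q_i$, and lift the results to $C$. Here $D^p$ lowers weights by at least $ph/2>h+1$, so it kills the generators. This gives (ii). Finally, $w(s_i^p)\ge ph/2>h+2$ for all $i$. On the monomials of weight $\le h+2$, the derivation $t^{-1}\ad q_i$ acts as $\pa/\pa s_i$. This gives (iii).
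\end{proof}

\begin{lemm}\label{exact}
The subalgebra $R=\K[u,q,y]$ of $\bar A$ is commutative, and
$$\LL=R+\sum_k\K[u,q]\,x_k$$
is a Lie algebra under $t^{-1}[\cdot,\cdot]$, with $R$ as an abelian ideal. Reduction modulo $t$ embeds $\LL$ as a Lie subalgebra in the Poisson algebra $\bar A/t\bar A$.
\end{lemm}
\begin{proof}
Let $f,g$ be among the $y_j,x_k$. The element $t^{-1}[f,g]$ is symmetric, commutes with the $q_i$, and has weight at most $h+2$. Expand it by Lemma \ref{darboux}(iii). Since $h+2<2(h-e)$, each monomial contains at most one factor from among $t$ and the $x_k$.

In case (a) this gives
\begin{equation}\label{rel}
t^{-1}[x_k,x_l]=\sum_j\varphi_jx_j+\varphi_0+t\psi,
\end{equation}
with $\varphi_j,\varphi_0,\psi\in\K[u,q]$. Every term is symmetric except the last, which changes sign under $\top$. Hence $\psi=0$.

In case (b), $J$ is empty. By hypothesis, the matrix of Poisson brackets of the generators lying in $N$ has all its minors of size $2n+1$ equal to zero. By the chain rule this remains true for the new generators. The minor with rows $q,s,y_i$ and columns $q,s,y_j$ is $\pm\{y_i,y_j\}$. So $t^{-1}[y_i,y_j]$ is divisible by $t$. It has weight at most $h$, so it lies in $\K t$, and it vanishes by symmetry. Thus $R$ is commutative.

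Still in case (b), $N$ is an ideal and the generators were changed only by elements of $A_N$. So $t^{-1}[x_k,y_j]\in R+tR$, and \eqref{rel} holds with $\varphi_j\in\K[u]$ and $\varphi_0,\psi\in R$. Symmetry again removes the terms in $tR$. The last assertion follows from the PBW basis.
\end{proof}

\subsection{The dimension estimate}

\begin{theorem}\label{reduce}
No perfect ideal of $\bg$ has a reducing filtration.
\end{theorem}
\begin{proof}
Keep the notation above and put $u^{1/6}=1$.

(I) \emph{Choice of a module.} The algebra $A$ is now free of finite rank over the central polynomial ring $\Lambda$ generated by $t$ and the $\zeta(\tilde a)$, where $a$ runs over the original generators of positive weight. The ordered monomials with exponents $<p$ in the new generators form a $\Lambda$-basis modulo $t$. So they span the fibres of $A$ over a dense open subset of $\Spec\Lambda$. By (G), there is also a dense open subset over which all simple modules have dimension $M(\g)$. Take a point in both sets, with $t=t_0\ne0$, and a simple module $V$ over it.

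The subspace of $V$ killed by $J$ is nonzero, and $\bar A$ acts on it. Let $V'$ be a minimal nonzero $\LL$-stable subspace of it. Putting the $s_i$ on the left in the spanning monomials gives
\begin{equation}\label{dim}
\dim V\le p^n\dim V'.
\end{equation}
Let $\lambda$ be the character of $R$ on a common eigenvector in $V'$. The elements $q_i-\lambda(q_i)$ and $(y_j-\lambda(y_j))^p$ commute with $\LL$, so they kill $V'$. Factoring them out turns $R$ into a finite-dimensional algebra $R'$, and turns $\LL$ into a Lie subalgebra
$$\LL'=R'\oplus\bigoplus_k\K x_k$$
of the Poisson algebra $P'=R'[x]$. By Lemma \ref{exact}, $V'$ is a simple $\LL'$-module, with $f$ acting as $f/t_0$.

\smallskip
(II) \emph{The $p$-envelope.} For $f\in\LL'$ and $j\ge0$, the derivation $X_f^{p^j}$ of $P'$ is Hamiltonian. Indeed, lift $f$ to $C/tC\subset P$, and write $X_f^{p^j}=X_F$ on $P$ by Lemma \ref{ham}. Then $F$ Poisson-commutes with $J$, and with all the $q_i$ modulo $J$. So, modulo $J$, it is a polynomial in the $q_i,y_j,x_k$ and the Poisson-central elements $s_i^p$. Setting $s_i^p=0$ gives the required element of $P'$.

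Let $\kk$ be a finite-dimensional $p$-envelope of $\LL'$. It is spanned by the iterated $p$-th powers of elements of $\LL'$. We have $[\kk,\kk]=[\LL',\LL']$, and $V'$ extends to a $\kk$-module \cite[\S\S2.5, 5.1]{SF}. Choose a basis of $\kk$ consisting of such powers. The Hamiltonians just found define a linear map $a\mapsto F_a$ from $\kk$ to $P'$ with
\begin{equation}\label{env}
[a,b]=\{F_a,F_b\}\qquad(a,b\in\kk).
\end{equation}
This is clear for $b\in\LL'$. For $b=f^{[p]^j}$ it follows by applying $X_f^{p^j-1}$ to $[f,a]=\{f,F_a\}$.

\smallskip
(III) \emph{Induction.} Apply Lemma \ref{mackey} to $\kk$, $R'$ and $V'$. The generators were changed only by elements of $A_N$. So there is a Lie homomorphism $\LL'\to\bg/N$ whose kernel is spanned by $R'$ and the $x_k\in N$. The image of $R'$ in the algebra $\h$ of Lemma \ref{mackey} is a line. Therefore
$$\dim[\h,\h]\le1+(\dim N-2n)+\dim[\bg/N,\bg/N]<\dim[\g,\g],$$
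and minimality applies to $\h$. After rescaling by $t_0$, we get $\dim V'\le p^{d(\eta)}$ for some $\eta\in\kk^*$ extending $\lambda$.

The values $q_i=\lambda(q_i)$, $y_j=\lambda(y_j)$, $s_i=0$ and $x_k=\eta(x_k)$, with $J$ sent to $0$, define a point of $\Spec P$. This point is a linear form $\mu\in\g^*$. By \eqref{env}, $2d(\eta)$ is at most the rank at $\mu$ of the matrix of brackets of the $y_j$ and $x_k$. By Lemma \ref{darboux}, that rank is $2d(\mu)-2n$. Now \eqref{dim} gives $M(\g)\le p^{d(\mu)}\le p^{r(\g)}$, a contradiction.
\end{proof}

\section{The conjecture in characteristic $p>3$}

Let $N$ be a minimal ideal of the semisimple algebra $\bg$. By Block's theorem \cite{Bl}, $N\cong S\otimes R$, with $S$ simple and $R=\OO(m;\underline1)$ for some $m\ge0$. Moreover, $\Der N=(\Der S\otimes R)\oplus\Der R$, and no proper nonzero ideal of $R$ is stable under the image of $\bg$ in $\Der R$. For generic $\xi$, the cocycle $\om_\xi|_N$ is a multiple of a fixed cocycle plus a generic coboundary. We construct a reducing filtration unless $N$ is simple and classical.

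\subsection{Current algebras}

\begin{lemm}\label{current}
If $R\ne\K$, then $N$ has a reducing filtration.
\end{lemm}
\begin{proof}
We first derive the shape of a cocycle $\om$ on $N$ (cf. \cite{NW}). For $a,b,c\in S$ put $\Phi_1(f,g)=\om([a,b]f,cg)$, and define $\Phi_2,\Phi_3$ by cyclic permutation of $a,b,c$. The cocycle identity reads
$$\Phi_1(ff',g)+\Phi_2(f'g,f)+\Phi_3(gf,f')=0.$$
Putting $f'=1$, and then $f=1$, gives
$$\Phi_2(g,f)=-\Phi_1(f,g)-\Phi_3(fg,1),\qquad\Phi_3(g,f)=-\Phi_1(f,g)-\Phi_2(fg,1).$$
Substituting back, we find
$$\Phi_1(ff',g)=\Phi_1(f,f'g)+\Phi_1(f',fg)-\Phi_1(1,ff'g).$$
As $S$ is perfect, it follows that $\om(af,bg)=\om(a,bfg)+\beta(a,b)(g\,df)$, with $\beta(a,b)\in(\Om^1_R)^*$. The form $\beta$ is symmetric because $\om$ is alternating, and it is invariant by the formula for $\Phi_2$. So $\beta=B\otimes\tau$, where $B$ is a nondegenerate invariant form on $S$ if $\beta\ne0$. For coboundaries, $\beta=0$.

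Suppose $\beta\ne0$ for $\om=\om_\xi$. The algebra $\bg$ fixes the class of $\om$, and hence fixes $\beta$. So the annihilator of $\tau$ in $R$ is $\bg$-stable, and therefore zero. Thus $\tau(\delta\,dz)\ne0$ for one of the coordinates $z$, where $\delta$ spans the socle of $R$. Put $N_j=S\otimes z^jR$. Then $\om(N_i,N_j)=0$ for $i+j>p$, and
$$\om(az^if,bz^{p-i}g)=i\,B(a,b)\,\tau(z^{p-1}fg\,dz)\qquad(1\le i\le p-1).$$
So (a) holds with $h=h'=p$ and $e=0$.

Suppose $\beta=0$ for all $\xi$. Then $\om_\xi(af,bg)=\int fg\,\Theta_\xi(a,b)$, where $\Theta$ is a matrix over $R\otimes S(\g)$. The invariance of the bracket shows that the ideal generated by the minors of $\Theta$ of a given size is stable under the diagonal action of $\g$. So the coefficients in $R$ of these minors generate a $\bg$-stable ideal, which is $0$ or $R$. Thus, for generic $\xi$, the matrix $\Theta_\xi$ has a unit minor of some size $\rho$, and all larger minors vanish. Filter $N$ by the powers of the maximal ideal of $R$, and take $h=m(p-1)$. Both $\om_\xi|_N$ and its leading form have rank $\rho\dim R$. So (b) holds.
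\end{proof}

\subsection{Cocycles on nongraded algebras}
From now on $N$ is simple, and we use the notation of \S\ref{simple}.

\begin{lemm}\label{cocycle}
Let $N$ be of type \textup{(S)} or \textup{(H)}, and not in the list of \textup{(C4)}. In type \textup{(S)} every cocycle is $\om_\sigma$, with $\sigma\in\Om^2_{-1}$ closed. In type \textup{(H)} every cocycle is $\int\sigma(a_f)\,g\,\sigma_0^{(r)}$, with $\sigma\in\Om^1_{-r-1}$ closed.
\end{lemm}
\begin{proof}
We have $N\cong d\Om_1^{m-2}$, respectively $N\cong d\Om^{m-1}_{r+1}$. Put $E=\Om^2_{-1}$, respectively $E=\Om^1_{-r-1}$. Then $N^*$ is the space of exact forms in $E$. A cocycle $\om$ gives a $1$-cocycle $\Delta:N\to E$ with exact values, defined by $\om(a,d\gamma)=\int\gamma\wedge\Delta(a)$.

Let $N^{(j)}$ be the standard filtration, by order of vanishing at the origin. The algebra $\gr N$ contains the graded simple algebra $G$ of the same type as an ideal, and $\gr_0N$ is $\mathfrak{sl}_m$ or $\mathfrak{sp}_m$. Let $\ell$ be the top degree of $G$. In the untwisted case $\gr N=G$. In the twisted case of type (S), $\gr N/G$ embeds in $H^{m-1}(\Om)$. In type (H), it is spanned by the leading term of $a_\varepsilon$ and, if $p\nmid r+1$, by the top Hamiltonian.

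In the twisted case choose $l$ with $c_l\ne0$. The algebra $N$ contains fields with arbitrary values at the origin. Taking $p$-th powers, we see that its $p$-closure in $\Der\widehat\OO$ contains an element
$$T=\pa_l^{p^{n_l}}+b,\qquad b\in W,\quad b(0)=0.$$
The first summand kills $\OO$ and multiplies $\varepsilon$ by $c_l$, while $T$ kills the defining form. So the linear part $b_0$ of $b$ multiplies the value of that form at the origin by $\kappa=-c_l$. Put $\theta=2\kappa$ in type (S) and $\theta=(r+2)\kappa$ in type (H). Then $\theta\ne0$. Since $T$ acts trivially on $H^2(N)$, we may assume that it acts nilpotently on $\om$.

(I) We claim that $\om(N^{(i)},N^{(j)})=0$ for $i+j>\ell$. Otherwise the leading form $\bar\om$ is a cocycle on $\gr N$ of degree $>\ell$.

Suppose $\bar\om|_G\ne0$. In type (S) with $m\ge4$ this contradicts (C2). In the other cases $N$ is twisted, and $\bar\om|_G=B(\delta\,\cdot,\cdot)$ with $\deg\delta\le-2$. So $\delta$ is a combination of the $\pa_i^{p^j}$ with $j\ge1$, and it commutes with $b_0$. But $b_0$ multiplies $B$ by $\pm\theta$, which contradicts nilpotency.

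Suppose $\bar\om|_G=0$. As $G$ is a perfect ideal, $\bar\om$ is then a form on $\gr N/G$, so $N$ is twisted. The element $b_0$ acts trivially on de Rham cohomology. Hence it acts on $\gr N/G$ with eigenvalue $-\kappa$, except on the top Hamiltonian, where the eigenvalue is $-(r+1)\kappa$. So it acts on $\Lambda^2(\gr N/G)$ by $-\theta$, again a contradiction.

(II) By the claim, $\Delta(N^{(j)})$ vanishes to order at least $j$ at the origin. So the leading part $\bar\Delta:\gr N\to\OO\otimes U$ has some degree $\nu\ge0$, where $U$ is the fibre of $E$ at the origin. No weight of $U$ is zero or a root of $\gr_0N$. Hence $U$ has no $\gr_0N$-invariants, and $H^1(\gr_0N,U)=0$.

The restriction of $\bar\Delta$ to the translations $\gr_{-1}N$ defines a $\gr_0N$-invariant class in $H^1(\Om)\otimes U$. This class is zero, because $\gr_0N$ acts trivially on $H^1(\Om)$. After subtracting the coboundary of an element of $E$ of order $\nu$, we may therefore assume that $\bar\Delta$ kills $\gr_{-1}N$, and also $\gr_0N$ if $\nu=0$. Then $\bar\Delta$ commutes with the translations and its values have no constant terms. So $\bar\Delta=0$. By induction on $\nu$, we get $\Delta(a)=L_a\sigma$ for some $\sigma\in E$.

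(III) Since $\Delta$ has closed values, $d\sigma$ is $N$-invariant. If it is nonzero, its value at the origin is a nonzero $\gr_0N$-invariant. This is impossible in type (S) with $m\ge4$. In the other cases that value is a multiple of the value of the defining form, and $T$ multiplies it by $\theta\ne0$, which is again impossible. Thus $d\sigma=0$ and $\Delta(a)=d(i_a\sigma)$, which gives the stated formulas.
\end{proof}

\subsection{Filtrations along a hypersurface}
Put $z=x_1$, so that $z^p=0$. A subscript $Y$ means restriction to the hypersurface $z=0$, that is, setting $z$ and $dz$ equal to zero. Put
$$W_j=z^{j+1}\OO\pa_1+\sum_{i>1}z^j\OO\pa_i,\qquad F^k\Om_s=z^k\Om_s+z^{k-1}dz\wedge\Om_s.$$
The differential preserves the filtration $F$, and $F^k/F^{k+1}$ is acyclic for $1\le k\le p-1$. The annihilator of $F^k$ under $\int$ is $F^{p+1-k}$. For $a\in W_j$ with $1\le j\le p-1$ we write
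\begin{equation}\label{lead}
a\equiv z^jb+z^{j+1}\varphi\,\pa_1\pmod{W_{j+1}},
\end{equation}
where $b$ is a field and $\varphi$ a function on $Y$, with $\varphi=0$ if $j=p-1$.

\begin{lemm}\label{cartan}
If $N$ is simple and nonclassical, it has a reducing filtration.
\end{lemm}
\begin{proof}
Each filtration below is a Lie filtration which $\Der N$ lowers by at most $1$, by the description of $\Der N$ in \S\ref{simple}. We verify condition (a) for $\om=\om_\xi$.

\smallskip
(I) \emph{Types \textup{(H)}, \textup{(K)}, and \textup{(W)} with $m=1$.} In the last case put $\Gamma=\Gamma_0=\OO$, with $f$ standing for $f\pa_1$. Let $N_j$ be the image of $z^{j+1}\Gamma\cap\Gamma_0$.

Leave aside the cocycle $\int f'''g$ for the moment. By Lemma \ref{cocycle}, (C1), (C3) and (C4), $\om$ is induced by a form $\int(Df)g$ on $\Gamma$, with $D$ a differential operator of order $\le1$. So $\om(zf,g)-\om(f,zg)=\int\theta fg$ for some coefficient $\theta$. It follows that $\om(z^if,z^jg)=0$ for $i+j>p$, and that
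$$\om(z^if,z^{p-i}g)=i\int\theta z^{p-1}fg.$$
Let $f_0$ generate the $\OO$-module $\Gamma$, and let $\delta$ span its socle. For the coboundary of $\eta$, the value $\theta(0)$ is a nonzero multiple of $\eta(\{zf_0,\delta\})$. As $\{zf_0,\delta\}$ is nonzero in $N$, the coefficient $\theta$ is a unit for generic $\xi$. For $i\ge2$, a test function $z^{p-i}g$ can be moved into $\Gamma_0$ by adding a multiple of $\delta$, without affecting the pairing with $z^i\Gamma$. So (a) holds with $h=h'=p-2$ and $e=0$.

If $\int f'''g$ occurs in $\om$, then $\om(z^if,z^jg)=0$ for $i+j>p+2$. For $i+j=p+2$ it is a nonzero multiple of $i(i-1)(i-2)\int z^{p-1}fg$. So (a) holds with $h=h'=p$ and $e=1$.

\smallskip
(II) \emph{Type \textup{(W)}, $m\ge2$.} Take $N_j=W_j$, $h=p-2$, $h'=p-1$ and $e=0$. By (C1), there is a generic $1$-form $\theta$ with
$$\om(a,a')=\int\theta([a,a'])=-\int\rho(a'),\qquad\rho=L_a\theta+g\theta,\quad g=\dv a.$$
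Let $a$ be as in \eqref{lead} with $\om(a,N_{h-j})=0$. This means that $\rho\in F^{j+2}$. Write $g\equiv z^j\gamma$ modulo $z^{j+1}$. We have $\rho=d(\theta(a))+i_ad\theta+g\theta$. Its $dz$-component shows that $\theta(a)\in z^{j+1}\OO$. Its other components then give
$$\theta_Y(b)=0,\qquad i_bd\theta_Y+\gamma\theta_Y=0.$$
If $m$ is even, $\theta_Y$ is a contact form, so $b=0$ and $\gamma=0$.

If $m=2r+1$, then $d\theta_Y$ is nondegenerate, and $b=-\gamma Z$, where $i_Zd\theta_Y=\theta_Y$. Write $\theta\wedge(d\theta)^{(r)}=f\,dx_1\wedge\dots\wedge dx_m$ and apply $L_a$. Since $L_a\theta=\rho-g\theta$ and $\rho,d\rho\in F^{j+2}$, we get $a(f)+(r+2)gf\in z^{j+1}\OO$. That is,
$$\gamma\,\bigl((r+2)f-Zf\bigr)=0\quad\text{on }Y.$$
The second factor is a unit for generic $\theta$, because it has value $2$ at the origin for
$$\theta=x_2^2\,dx_1+(1+x_2)dx_3+x_4dx_5+\dots+x_{m-1}dx_m.$$
So again $\gamma=0$ and $b=0$. In both cases $\gamma=(j+1)\varphi$, and hence $a\in N_{j+1}$.

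\smallskip
(III) \emph{Type \textup{(S)}.} Identify $a$ with $i_av$, and put $N_j=d(F^{j+1}\Om_1^{m-2})\subset W_j$. This is a Lie filtration, because $[a,a']$ corresponds to $\pm d(i_ai_{a'}v)$. By the acyclicity of $F^k/F^{k+1}$, we have $N_j\cap W_{j+1}=N_{j+1}$ for $j\ge1$. Take $h'=p-1$ and $e=0$. Take $h=p-1$ if $m$ is odd, and $h=p-2$ if $m$ is even.

Let $\om=\om_\sigma$, where $\sigma$ is generic in its cohomology class. Let $a\in N_j$ be as in \eqref{lead}, with $\om(a,N_{h-j})=0$. Since $\om(a,d\gamma)=\pm\int\gamma\wedge d(i_a\sigma)$, this means that $d(i_a\sigma)\in F^{p-h+j}$. In particular $d(i_a\sigma)\in F^{j+1}$, which gives $i_b\sigma_Y=0$. If $m$ is odd, $\sigma_Y$ is nondegenerate, so $b=0$.

If $m=2r$, then $\sigma$ is nondegenerate, and the kernel of $\sigma_Y$ is generated by a field $b_1$ not vanishing at the origin. Write $\sigma^{(r)}=fv$. Then
$$a(f)\,v=d(i_a\sigma)\wedge\sigma^{(r-1)}\in F^{j+2},$$
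so $b(f)=0$ on $Y$. For generic $\sigma$, $b_1(f)$ does not vanish at the origin. Indeed, this is an open condition on the $1$-jet of $\sigma$, and it holds for $\sum dx_{2i-1}\wedge dx_{2i}+c\,d(x_2x_3\,dx_4)$ with suitable $c\in\K$. So $b=0$ here too. In both cases $L_av=0$ now gives $\varphi=0$, and $a\in N_{j+1}$.

By Lemma \ref{cocycle}, only the untwisted algebras with $m=3$ remain. There (C4) shows that every cocycle kills $N_i\times N_j$ for $i+j>p-1$. As $h=h'$, condition (a) is open among such cocycles. It holds for generic coboundaries by the above, and hence for generic $\xi$.

\smallskip
(IV) \emph{Type \textup{(M)}.} Give $z$ degree $1$. Give the $\OO$-basis $\pa_1,\tilde\pa_1,1,\pa_2,\tilde\pa_2$ the degrees $-1,-\frac23,-\frac13,0,\frac13$. The bracket formulas \cite[\S4.3]{St} show that this defines a Lie filtration. The form $B$ induces a nondegenerate form of degree $\frac{10}3$ on $\gr N$. We have $\om=B(\delta\,\cdot,\cdot)$, and for generic $\xi$ the leading part of $\delta$ is $\ad(\psi\pa_1)$, with $\psi$ a unit on $Y$. On $\gr N$ this operator acts as $\psi\,\pa/\pa z$ on coefficients, plus a term carrying the $\pa_2$- and $\tilde\pa_2$-components into the $\pa_1$- and $\tilde\pa_1$-components. So it is injective in degrees $>\frac13$. Thus (a) holds with $h=h'=\frac{13}3$ and $e=\frac13$.
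\end{proof}

\subsection{The classical case}

\begin{theorem}\label{big}
Theorem \ref{main} holds for $p>3$.
\end{theorem}
\begin{proof}
By Theorem \ref{reduce} and Lemmas \ref{current} and \ref{cartan}, all minimal ideals $S_i$ of $\bg$ are simple and classical. So $\bigoplus S_i\subset\bg\subset\bigoplus\Der S_i$, where $\Der S_i$ is the Lie algebra of the adjoint group. Hence $\bg$ is the sum of a torus and of the one-dimensional root spaces of the $S_i$.

Lifts to $\g$ of toral elements of $\bg$ satisfy $(\ad x)^p=\ad x$, because the $p$-th power of $\ad x$ is inner. So the preimage $\mathfrak t$ of the torus is abelian, and it is a torus for a suitable $p$-map on $\g$. Choose $\xi$ vanishing on the root spaces of $\g$ and nonzero on every $[\g_\alpha,\g_{-\alpha}]$. The radical of $\om_\xi$ is $\mathfrak t$. So $M(\g)=p^{r(\g)}$ by (F1), and there is no counterexample.
\end{proof}

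\section{Characteristics $2$ and $3$, and consequences}

In this section $A=U_t(\g)$. We first reduce the theorem to a statement about almost central elements of $A$. We then lift $S(\g)$ to $A$ equivariantly for a single derivation. The use of equivariant liftings for this problem goes back to Mil'ner \cite{Mi}.

\subsection{Almost central elements}

\begin{lemm}\label{crit}
Suppose that, for all $\nu\ge1$ and $f,f'\in A$,
\begin{equation}\label{star}
[f,A]+[f',A]\subset t^{\nu+1}A\quad\Longrightarrow\quad[f,f']\in t^{\nu+2}A.
\end{equation}
Then $M(\g)\le p^{r(\g)}$.
\end{lemm}
\begin{proof}
Let $L$ be the fraction field of $S(\g)$, and let $L_0$ be its Poisson centre. The $L$-span $\mathcal F$ of the $X_a$, $a\in\g$, is a restricted Lie algebra of derivations, of dimension $2r(\g)$. By Jacobson's Galois theory, $[L:L_0]=p^{2r(\g)}$, and the kernel of $L\otimes\g\to\mathcal F$ is spanned by $dL_0$. Identify $L^p$ with the fraction field of $\K[\zeta(\g)]$, and put $\widehat A=A\otimes_{\K[\zeta(\g)][t]}L^p[[t]]$. Then $\widehat A/t\widehat A=L$.

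Suppose that every element of $L_0$ has a lift $f$ with $[f,\widehat A]\subset t^{\nu+1}\widehat A$. This is true for $\nu=1$. The operator $t^{-\nu-1}\ad f$ induces a derivation $v$ of $L$. It kills $L_0$ by \eqref{star}, after clearing central denominators. Its restriction to $\g$ is a $1$-cocycle, and $[f,\zeta(a)]=0$ gives
\begin{equation}\label{res}
v(a^{[p]})=X_a^{p-1}v(a).
\end{equation}
So $v$ defines an extension of $L$ by $L$ in the category of restricted $\mathcal F$-modules. This extension splits by Cartier descent. Thus $v(a)=X_a(g)$ for some $g\in L$, and adding $t^\nu$ times a lift of $g$ to $f$ increases $\nu$ by one.

In the limit, all of $L_0$ lifts to the centre of $\widehat A$. So the division algebra $\widehat A[t^{-1}]$ has dimension at most $p^{2r(\g)}$ over its centre. It contains $U(\g)$, and (F2) applies.
\end{proof}

\subsection{Semisimplification}
Let $p\le3$. The modules over the Hopf algebra $\K[D]/(D^p)$, with $D$ primitive, admit an additive symmetric monoidal functor $\mathsf F$ to vector spaces if $p=2$, and to super vector spaces if $p=3$. It kills free modules and sends $\K$ to the even line. For $p=3$ it sends the Jordan block of size $2$ to the odd line. See \cite{EO}, and \cite{Ka} for its application to Lie algebras.

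\begin{lemm}\label{tame}
Let $p\le3$ and $y\in\g$, with $D=\ad y\ne0$ and $D^p=0$. Then $A\cong S(\g)[t]$ as a $\K[t,D]$-module, by a map which is the identity modulo $t$.

The superalgebra $\mathsf F(A)$ is supercommutative modulo $t$. It is free of rank $2^\ell$ over a subalgebra $U_t(\g_0)[\zeta_1,\dots,\zeta_k]$, where the $\zeta_i$ are central variables and $\g_0$ is restrictable with $\dim\g_0<\dim\g$. The $p$-centre of $U_t(\g_0)$, for a suitable $p$-map, is central in $\mathsf F(A)$. If $p=2$, then $\ell=0$.
\end{lemm}
\begin{proof}
Let $E\subset\g$ be a Jordan block of size at least $2$, with generator $a$. Then $S(E)/(a^p)$ is the direct sum of $\K$, of a free module, and of $E$ if $p=3$ and $\dim E=2$. For $\dim E=2$ this is immediate: the component of each degree $\ge p-1$ is a single block of size $p$. For $\dim E=3$ it follows by induction on the degree, using multiplication by $D^2a$.

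All these summands lift equivariantly to $A$, and $a^p$ lifts to the central element $\zeta(a)$. Multiplying the lifts over the blocks of a Jordan decomposition of $\g$ gives the isomorphism. It also shows that $\mathsf F(A)$ has a PBW basis in the images of the blocks of size $1$, of the odd blocks, and of the $\zeta(a)$. The blocks of size $1$ span
$$\g_0=\ker D/(\ker D\cap D\g),$$
which is a quotient of the restricted subalgebra $\ker D$ of $\g$. The remaining assertions follow.
\end{proof}

\begin{theorem}\label{small}
Theorem \ref{main} holds for $p=2,3$.
\end{theorem}
\begin{proof}
We use induction on $\dim\g$ and verify \eqref{star}. Suppose that it fails for $f,f'$, and put $c=t^{-\nu-1}[f,f']$. Choose $\xi$ with $d(\xi)=r(\g)$ at which $c$, taken modulo $t$, does not vanish. The stabilizer $\g_\xi$ is an abelian restricted subalgebra, since $\xi$ is regular, and it contains $d_\xi f$.

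Let $v$ be the derivation of $S(\g)$ induced by $t^{-\nu-1}\ad f'$. The linear form $x\mapsto v(x)(\xi)$ on $\g_\xi$ is nonzero at $d_\xi f$. It vanishes on $\z$, and on $p$-th powers by \eqref{res}. So the $p$-th power map on $\ad\g_\xi$ is not bijective. Hence there is $y\in\g_\xi$ as in Lemma \ref{tame}.

We have $Df,Df'\in t^\nu A$. By that lemma, we can make $f$ and $f'$ invariant under $D$ by changing them modulo $t^\nu$. This preserves the hypothesis of \eqref{star} and the class of $c$ modulo $t$. Their images in $B=\mathsf F(A)$ are even, and they are central modulo $t^{\nu+1}$. Evaluation at $\xi$ is a $D$-invariant character of $S(\g)$. So it induces a character of $B/tB$, and $c$ is not nilpotent there.

Put $r=r(\g_0)$. Let $K$ be the fraction field of the ring generated by the $p$-centre of $\g_0$ and the $\zeta_i$. Let $K'$ be an algebraic closure of $K((t))$, with valuation ring $O$. Let $V$ be a simple module over $B\otimes K'$. Reducing the image of $B\otimes O$ in $\End V$ modulo the maximal ideal of $O$ gives a local algebra $Q$ of dimension $(\dim V)^2$.

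Choose $a_1,\dots,a_{2r}\in\g_0$ with $\det([a_i,a_j])\ne0$ in $S(\g_0)$. The $2r+2$ derivations
$$t^{-1}\ad a_i,\qquad t^{-\nu-1}\ad f,\qquad t^{-\nu-1}\ad f'$$
act on $Q$. Their values on the central elements $a_j,f',f$ form an invertible block triangular matrix. So $Q$ has central nilpotent elements $e_j$ and derivations $D_i$ with $D_ie_j=\delta_{ij}$, for $1\le i,j\le 2r+2$. Filter $Q$ by the powers of the ideal $(e_1^p,\dots,e_{2r+2}^p)$. Each layer is free over the truncated polynomial ring in the $e_j$, because its Fitting ideals are stable under all partial derivatives. (This argument follows \cite{PSk}.) Hence $p^{r+1}$ divides $\dim V$.

On the other hand, by induction and (F2), a simple module for $\g_0$ at this generic point has dimension $p^r$. Inducing it to $B\otimes K'$ gives a module of dimension $2^\ell p^r$. This is not divisible by $p^{r+1}$, a contradiction.
\end{proof}

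Theorems \ref{big} and \ref{small} together prove Theorem \ref{main}.

\subsection{Consequences}
The first consequence determines $M$ for all finite-dimensional Lie algebras, including the counterexamples of \cite{To}.

\begin{coro}
Let $L$ be a finite-dimensional Lie algebra over $\K$, and let $\mathcal L$ be a finite-dimensional $p$-envelope of $L$. Then $M(L)=p^{(\dim\mathcal L-\ind\mathcal L)/2}$.
\end{coro}
\begin{proof}
Simple $L$-modules extend to $\mathcal L$. Simple $\mathcal L$-modules stay simple over $L$, since $x^p-x^{[p]}$ acts on them by scalars. So $M(L)=M(\mathcal L)$.
\end{proof}

The second answers the question with which we began. It shows that the twists of \cite{HW} are typical.

\begin{coro}
Let $\g$ be a finite-dimensional restricted Lie algebra over $\K$. Every Drinfel'd twist of $\mathbf u(\g)$ is gauge equivalent to a twist of $\mathbf u(\h)$, where $\h\subset\g$ is a restricted subalgebra carrying a nondegenerate $2$-cocycle.
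\end{coro}
\begin{proof}
By \cite{Ge}, we may assume that the twist belongs to some $\mathbf u(\h)$ and that the twisted coalgebra is simple. Its dual algebra is then $\End V$, with $\dim V=p^{\dim\h/2}$. This is a Hopf--Galois object, so it has no proper nonzero $\h$-stable right ideals. Hence $V$ is a simple module over a restrictable one-dimensional central extension $\widehat\h$ of $\h$. By Theorem \ref{main}, $2r(\widehat\h)\ge\dim\h$. So some $\om_\xi$ is nondegenerate on $\h$.
\end{proof}

\begin{thebibliography}{MST}

\bibitem[BK]{BK} R. Bezrukavnikov and D. Kaledin, \textit{Fedosov quantization in positive characteristic}, J. Amer. Math. Soc. \textbf{21} (2008), 409--438.

\bibitem[Bl]{Bl} R.E. Block, \textit{Determination of the differentiably simple rings with a minimal ideal}, Ann. of Math. \textbf{90} (1969), 433--459.

\bibitem[Dz]{Dz} A.S. Dzhumadil'daev, \textit{Central extensions and invariant forms of Cartan type Lie algebras of positive characteristic}, Funct. Anal. Appl. \textbf{18} (1984), 331--332.

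\bibitem[EO]{EO} P. Etingof and V. Ostrik, \textit{On semisimplification of tensor categories}, arXiv:1801.04409.

\bibitem[F1]{Fa1} R. Farnsteiner, \textit{Central extensions and invariant forms of graded Lie algebras}, Algebras Groups Geom. \textbf{3} (1986), 431--455.

\bibitem[F2]{Fa2} R. Farnsteiner, \textit{Dual space derivations and $H^2(L,F)$ of modular Lie algebras}, Canad. J. Math. \textbf{39} (1987), 1078--1106.

\bibitem[Ge]{Ge} S. Gelaki, \textit{Module categories over affine group schemes}, Quantum Topol. \textbf{6} (2015), 1--37.

\bibitem[HW]{HW} N. Hu and X. Wang, \textit{Quantizations of generalized-Witt algebra and of Jacobson-Witt algebra in the modular case}, J. Algebra \textbf{312} (2007), 902--929.

\bibitem[Ka]{Ka} A.S. Kannan, \textit{New constructions of exceptional simple Lie superalgebras with low characteristic using tensor categories}, Transform. Groups (2022).

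\bibitem[Ma]{Ma} C. Ma, \textit{Reduced enveloping algebras and the index of the restricted Melikian algebra}, arXiv:2612.02248.

\bibitem[MP]{MP} C. Ma and A. Premet, \textit{The Harish-Chandra centre and the Azumaya locus of the second Witt--Jacobson Lie algebra}, arXiv:2611.41193.

\bibitem[MST]{MST} B. Martin, D. Stewart and L. Topley, with an appendix by A. Tikaradze, \textit{A proof of the first Kac--Weisfeiler conjecture in large characteristics}, Represent. Theory \textbf{23} (2019), 278--293.

\bibitem[Mi]{Mi} A.A. Mil'ner, \textit{Maximal degree of irreducible Lie algebra representations over a field of positive characteristic}, Funct. Anal. Appl. \textbf{14} (1980), 136--137.

\bibitem[NW]{NW} K.-H. Neeb and F. Wagemann, \textit{The second cohomology of current algebras of general Lie algebras}, Canad. J. Math. \textbf{60} (2008), 892--922.

\bibitem[Pr]{Pr} A. Premet, \textit{Special transverse slices and their enveloping algebras}, Adv. Math. \textbf{170} (2002), 1--55.

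\bibitem[PSk]{PSk} A. Premet and S. Skryabin, \textit{Representations of restricted Lie algebras and families of associative $\mathcal L$-algebras}, J. Reine Angew. Math. \textbf{507} (1999), 189--218.

\bibitem[PSt]{PSt} A. Premet and H. Strade, \textit{Simple Lie algebras of small characteristic VI. Completion of the classification}, J. Algebra \textbf{320} (2008), 3559--3604.

\bibitem[Sh]{Shi} Y. Shi, \textit{Simple modules of restricted Lie algebras}, arXiv:2612.08351.

\bibitem[S1]{SkD} S. Skryabin, \textit{Isomorphisms and derivations of modular Lie algebras of Cartan type}, Russian Math. Surveys \textbf{42}:6 (1987), 245--246; \textit{Modular Lie algebras of Cartan type over algebraically non-closed fields I}, Comm. Algebra \textbf{19} (1991), 1629--1741.

\bibitem[S2]{SkP} S. Skryabin, \textit{Representations of the Poisson algebra in prime characteristic}, Math. Z. \textbf{243} (2003), 563--597.

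\bibitem[S3]{SkN} S. Skryabin, \textit{The normal shapes of the symplectic and contact forms over algebras of divided powers}, arXiv:1906.11496.

\bibitem[St]{St} H. Strade, \textit{Simple Lie Algebras over Fields of Positive Characteristic, I. Structure Theory}, Walter de Gruyter, 2004.

\bibitem[SF]{SF} H. Strade and R. Farnsteiner, \textit{Modular Lie Algebras and Their Representations}, Marcel Dekker, 1988.

\bibitem[To]{To} L. Topley, \textit{A non-restricted counterexample to the first Kac--Weisfeiler conjecture}, Proc. Amer. Math. Soc. \textbf{145} (2017), 1937--1942.

\bibitem[WK]{KW} B.Yu. Weisfeiler and V.G. Kac, \textit{Irreducible representations of Lie $p$-algebras}, Funct. Anal. Appl. \textbf{5} (1971), 111--117.

\bibitem[Za]{Za} H. Zassenhaus, \textit{The representations of Lie algebras of prime characteristic}, Proc. Glasgow Math. Assoc. \textbf{2} (1954), 1--36.

\end{thebibliography}

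\end{document}
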